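# Irreducible p-adic Banach representations without an infinitesimal character

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd and let $F\neq\mathbb Q_p$ be a finite extension of $\mathbb Q_p$. We construct an absolutely irreducible admissible unitary Banach representation of $\mathrm{PGL}_2(F)$ of the largest possible Gelfand–Kirillov dimension, $3[F:\mathbb Q_p]$. This disproves the Dospinescu–Schraen conjecture on infinitesimal characters. We also construct a cyclic admissible mod $p$ representation of infinite length. Along the way we show that every nonzero two-sided ideal in the mod $p$ Iwasawa algebra of an almost simple uniform group is open.

## 1. Introduction

Dospinescu and Schraen [DS] conjectured that, for an absolutely irreducible admissible Banach representation $\Pi$ of a $p$-adic reductive group, the locally analytic vectors $\Pi^{\rm la}$ have an infinitesimal character. See [DPS1, §1.2], which also records that it is unknown whether $\Pi^{\rm la}$ has finite length.

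Put $d=[F:\mathbb Q_p]$ and write $\delta$ for Gelfand–Kirillov dimension. The best previous results are as follows.

* The conjecture holds if $\Pi^{\rm la}$ is itself absolutely irreducible [DS].
* It holds for unitary representations of $\mathrm{GL}_2(\mathbb Q_p)$, and these have reductions of finite length [Do, Pa1, CDP].
* Many Hecke eigenspaces in completed cohomology have an infinitesimal character [DPS1].
* For $\mathrm{GL}_2(F)$, an infinitesimal character forces $\delta<2d$ [DPS2]. For odd $p$ it forces $\delta\in\{0,d\}$ [So1, Zh] and, for unitary representations with a central character, a reduction of finite length [DLLM].

**Theorem A.** *Let $p$ be odd and $F\ne\mathbb Q_p$. Over some finite extension of $\mathbb Q_p$ there is an absolutely irreducible admissible unitary Banach representation $\Pi$ of $\mathrm{GL}_2(F)$, with trivial central character, such that $\delta(\Pi)=3d$. The representation $\Pi^{\rm la}$ has no infinitesimal character. Both $\Pi^{\rm la}$ and the reduction of $\Pi$ have infinite length.*

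Thus, for odd $p$, the conjecture holds for unitary representations of $\mathrm{GL}_2(F)$ if and only if $F=\mathbb Q_p$.

Emerton conjectured that finitely generated admissible smooth mod $p$ representations have finite length, and proved this for $\mathrm{GL}_2(\mathbb Q_p)$ [Em, §2.3]. This also fails.

**Theorem B.** *For the same $p$ and $F$, there is an admissible smooth representation of $\mathrm{PGL}_2(F)$ over a finite field of characteristic $p$ that is generated by one vector, has $\delta=3d$, and has infinite length.*

Both proofs use the following answer to a question of Ardakov and Brown [AB1]. The case of open subgroups of $\mathrm{SL}_2(\mathbb Z_p)$ is due to Ardakov, Wei and Zhang [AWZ].

**Theorem C.** *Let $U$ be a uniform pro-$p$ group whose Lie algebra is simple over $\mathbb Q_p$, and let $k$ be a finite field of characteristic $p$. Every nonzero two-sided ideal of $k[[U]]$ has finite codimension.*

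**Method.** Fust [Fu] uses the resolution given by the Bruhat–Tits building to reduce $\operatorname{Ext}^i_G(\mathbf 1,-)$ to stabilizers of facets, and then passes to Banach representations through their reductions. She obtains finiteness theorems. We apply the same resolution with a supersingular $\pi$ in place of $\mathbf 1$. A dimension count shows that $\operatorname{Ext}^1_G(\pi,\Omega)$ is very large when $\Omega$ is a suitable space of mod $p$ automorphic forms. We then change the gluing of the stabilizers in a lift of $\Omega$, so that no small subrepresentation lifts modulo the square of a uniformizer. Constructing representations by such gluing goes back to Paškūnas [Pa2].

Theorems A and B depend on the thesis [So2] and the preprints [Zh, DLLM], and only through statement (Q) below. Theorem C is independent of them.

## 2. Notation and arithmetic input

Let $L/\mathbb Q_p$ be a sufficiently large finite extension, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$. Let $F$ have ramification index $e$, residue cardinality $q$ and maximal ideal $\mathfrak p=(\varpi_F)$. Put $G=\mathrm{PGL}_2(F)$ and $K=\mathrm{PGL}_2(\mathcal O_F)$, and let $I\subset K$ be the upper Iwahori subgroup. Set
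$$w=\begin{pmatrix}0&1\\ \varpi_F&0\end{pmatrix},\qquad t=\begin{pmatrix}\varpi_F&0\\0&1\end{pmatrix},\qquad \tilde I=I\langle w\rangle .$$
Then $G=K*_I\tilde I$, with $[K:I]=q+1$ and $[\tilde I:I]=2$.

Let $N_i$ and $\bar N_i$ be the upper and lower unipotent groups with entry in $\mathfrak p^i$. Put $T_0=\operatorname{diag}(\mathcal O_F^\times,1)$ and $T_i=\operatorname{diag}(1+\mathfrak p^i,1)$ for $i\geq1$. For $n\ge1$ put
$$K_n=N_nT_n\bar N_n,\qquad J_n=N_{n-1}T_n\bar N_n=\langle K_n,wK_nw\rangle .$$
We have $K_n\lhd K$, $J_n\lhd\tilde I$ and $J_{n+1}\subset K_n$. Fixing coset representatives, put $S=\sum_{u\in N_0/N_1}ut$.

We use standard dimension theory for Iwasawa algebras [AB1]. Let $X$ be an admissible smooth $k$-representation and $U$ an open uniform subgroup. The dual $X^\vee$ is a finitely generated right module over the noetherian domain $k[[U]]$, and
$$\dim_k X^{U^{p^r}}\asymp p^{r\delta(X)}.$$
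In an extension, $\delta$ is the maximum of the dimensions of the two pieces, and multiplicities in that dimension add. One has $\delta(X)<3d$ exactly when $X^\vee$ is torsion. A unitary admissible Banach representation has the same dimension as its reduction. Admissible representations satisfy the descending chain condition on closed subrepresentations.

We quote the following result.

> **(Q)** Let $p$ be odd, let $E$ be totally real with $E\otimes\mathbb Q_p=F$, and let $D/E$ be a totally definite quaternion algebra split at $p$. Consider $k$-valued automorphic forms on $D^\times$ of fixed tame level, trivial central character and infinite level at $p$. A Hecke eigenspace whose Galois representation is absolutely irreducible has finite length, and its infinite-dimensional constituents have $\delta=d$.

Such an eigenspace satisfies the Casimir annihilation condition by [So2, proof of Theorem 5.3.1]; see [DLLM, §1]. That condition passes to subquotients. It gives the dimension by [Zh, Theorem 1.1] and finite length by [DLLM]. In the generic unramified case, the dimension of the eigenspace was first computed in [BHHMS].

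**Proposition 2.1.** *For odd $p$ there is a nonzero admissible unitary Banach representation of $G$, with unit ball $\Theta$ and reduction $\Omega=\Theta/\varpi$, such that:*

(a) *For every compact open $H$, the representation $\Theta|_H$ is a direct summand of some $C(H,\mathcal O)^n$. In particular, $\Omega|_H$ is injective and $\delta(\Omega)=3d$.*

(b) *$\Omega$ has no nonzero finite-dimensional subrepresentation, and $S$ is nilpotent on $\Omega^{J_1}$.*

(c) *A commutative complete noetherian local $k$-algebra $\mathbb T$ with residue field $k$ acts on $\Omega$ by $G$-endomorphisms, and every vector is killed by a power of $\mathfrak m_{\mathbb T}$. The representation $\Omega[\mathfrak m_{\mathbb T}]$ has finite length, and its infinite-dimensional constituents have $\delta=d$.*

*Proof.* By Krasner's lemma, choose $E$ as in (Q). Let $v$ be its place above $p$ and $v'$ another finite place. Choose a totally definite $D$ split at all finite places except possibly $v'$. Choose a CM quadratic extension $E'/E$ inert at $v$ and $v'$.

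Extend the quadratic character of $E'/E$ to a unitary Hecke character $\psi$ of $E'$. The product of the compact groups $E_y'^\times/E_y^\times$, for $y\mid\infty vv'$, embeds in $\mathbb A_{E'}^\times/E'^\times\mathbb A_E^\times$. We may therefore prescribe $\psi$ at these places, subject to its restrictions to the $E_y^\times$.

Take $z/|z|$ at the infinite places, and a character different from its conjugate at $v'$. The automorphic induction of $\psi$ has parallel weight two and trivial central character, and transfers to $D^\times$. Twisting $\psi_v$ by a tame character of order $q+1$ changes the ratio of $\psi_v$ and its conjugate by a character of order $(q+1)/2>1$. So we can also arrange that the residual Galois representation $\bar r$ is absolutely irreducible at $v$.

Let $\Theta$ be the $\bar r$-localization of the continuous $\mathcal O$-valued automorphic forms on $PD^\times$ of sufficiently small tame level. Compact open subgroups of $G$ act freely, with finitely many orbits, on the underlying double coset space. This gives (a).

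The completed Hecke algebra is a quotient of the universal deformation ring of $\bar r$, so it is noetherian. Its reduction satisfies (c) by (Q).

The group $\mathrm{SL}_2(F)$ acts trivially on finite-dimensional smooth representations. Forms invariant under it are Eisenstein by strong approximation, so they do not occur in $\Omega$. Finally, a nonzero eigenvalue of $S$ on $\Omega^{J_1}$ would lift to a unit eigenvalue on a classical eigenform. That form would be nearly ordinary, so its Galois representation would be reducible at $v$ [Wi, Hi]. This proves (b). ∎

## 3. Two-sided ideals and a counting formula

### Proof of Theorem C

The use of commutators with high $p$-th powers comes from [AWZ, Ar]. Step 3 adapts Berkovich's construction of multiplicative seminorms [Be, §1.2].

Let $\Lambda=k[[U]]$, with maximal ideal $\mathfrak m$. Let $\mathfrak u$ be the $\mathbb Z_p$-Lie algebra of $U$, with basis $(x_i)$, and put $\mathfrak g=\mathfrak u[1/p]$. The ring $\operatorname{gr}\Lambda$ is polynomial on the symbols of the elements $\exp(x_i)-1$.

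Let $\mathfrak a$ be a two-sided ideal of infinite codimension. We show that $\mathfrak a=0$. Let $s\ge1$ be the Krull dimension of $\operatorname{gr}(\Lambda/\mathfrak a)$. After renumbering, the first $s$ variables are algebraically independent in this ring. Put $\mathfrak u'=\bigoplus_{i\le s}\mathbb Z_px_i$, and consider the commutative Iwasawa algebras
$$C'=k[[\mathfrak u']]\subset C=k[[\mathfrak u]].$$
Write $\operatorname{ord}$ for the order of a power series in $C$. The group $U$ acts on $C$ by the adjoint action, written $P\mapsto{}^uP$. We view elements of Iwasawa algebras as measures.

**Step 1: an asymptotic order function.** For $P\in C$, let $P_r\in\Lambda$ be its pushforward under $x\mapsto\exp(p^rx)$. The exponential induces a group isomorphism $p^r\mathfrak u/p^{2r}\mathfrak u\cong U^{p^r}/U^{p^{2r}}$. Hence
$$(PQ)_r\equiv P_rQ_r \pmod{\mathfrak m^{p^{2r}}},\qquad uP_r=({}^uP)_r\,u. \tag{1}$$
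Moreover, $P_r\in\mathfrak m^{np^r}$ whenever $\operatorname{ord}P\ge n$ and $p^r\ge n$.

Put $o(\lambda)=\sup\{n:\lambda\in\mathfrak a+\mathfrak m^n\}$, write $|k|=p^\kappa$, and define
$$\nu(P)=\lim_{r\to\infty,\ \kappa\mid r}p^{-r}o(P_r)\in[0,\infty].$$
The limit exists because $P_{r+\kappa}=(P^{p^\kappa})_r$, which gives $o(P_{r+\kappa})\ge\min(p^\kappa o(P_r),p^{2r})$. The function $\mu=\nu$ satisfies
$$\begin{gathered}\mu(1)=0,\qquad \mu\ge\operatorname{ord},\qquad \mu(P+Q)\ge\min(\mu(P),\mu(Q)),\\ \mu(PQ)\ge\mu(P)+\mu(Q),\qquad \mu(P^n)=n\mu(P).\end{gathered}\tag{2}$$
The last identity is immediate when $n$ is a power of $p^\kappa$, and follows in general from the product inequality. By algebraic independence, $\nu=\operatorname{ord}$ on $C'$.

**Step 2: an interpolation inequality.** Let $\mathcal F$ be the $C$-algebra of functions $U\to C$ that are finite sums $\Phi(u)=\sum_iQ_i\,{}^uP_i$. Suppose that $W\subset U$ is open and closed, and that $\lambda(W)\ne0$ for some $\lambda\in\mathfrak a$. We claim that $\mu=\nu$ satisfies
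$$\mu(Q)\ \ge\ \inf_{u\in U}\mu\big(\Phi(u)-1_W(u)Q\big)\qquad(\Phi\in\mathcal F,\ Q\in C).\tag{3}$$

Put $\Delta=\Phi-1_WQ$. By (1), the element $\sum_i(Q_i)_r\lambda(P_i)_r$ of $\mathfrak a$ is congruent modulo $\mathfrak m^{p^{2r}}$ to
$$Q_r\cdot\lambda|_W+\int_U\Delta(u)_r\,u\,d\lambda(u).$$
Suppose that $\nu(\Delta(u))>b$ for all $u$. Being continuous, $\Delta$ takes finitely many values modulo elements of order at least $b$. So $o(\Delta(u)_r)\ge bp^r$ for all $u$ once $r$ is large, and the integral satisfies the same bound. The measure $\lambda|_W$ has nonzero total mass, so it is a unit of $\Lambda$. Therefore $o(Q_r)\ge bp^r$, which proves (3).

**Step 3: passage to a valuation.** Consider all functions $\mu$ that satisfy (2), satisfy (3) for all the sets $W$ above, and agree with $\operatorname{ord}$ on $C'$. These conditions pass to suprema of chains. For (3), this again uses the finiteness of the set of values of $\Delta$ modulo high order. By Zorn's lemma, choose a maximal $\mu$.

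For $Z\in C$ with $\mu(Z)<\infty$, form the increasing limit
$$\mu_Z(P)=\lim_n\big(\mu(PZ^n)-n\mu(Z)\big)\ \ge\ \mu(P).$$
It satisfies (2). It satisfies (3) because we may apply (3) to $Z^n\Phi$ and $Z^nQ$ and pass to the limit. Also $\mu_Z(ZP)=\mu(Z)+\mu_Z(P)$.

If $0\neq Z\in C'$, then $\mu_Z=\operatorname{ord}$ on $C'$, so $\mu_Z=\mu$ by maximality. Thus $\mu(ZP)=\mu(Z)+\mu(P)$ for $Z\in C'$ and $P\in C$. This in turn shows that $\mu_Z=\operatorname{ord}$ on $C'$ for every $Z$ with $\mu(Z)<\infty$. Using maximality again, we get $\mu(PQ)=\mu(P)+\mu(Q)$ for all $P,Q$. So $\mu$ defines a valuation on the field $\mathbb K=\operatorname{Frac}(C/\mu^{-1}(\infty))$.

**Step 4: approximation.** Let $\mathfrak k\subset\mathfrak g$ be spanned by the kernel of the character $\mathfrak u\to\mathbb K^\times$. This kernel is closed and saturated, and meets $\mathfrak u'$ trivially. Hence $\dim\mathfrak k\le\dim\mathfrak g-s$. Put
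$$H=\{u\in U:(\operatorname{Ad}u-1)\mathfrak g\subset\mathfrak k\}.$$

The continuous $\mathbb K$-valued functions $u\mapsto{}^uP$ factor through $H\backslash U$ and separate its points. By Kaplansky's non-archimedean Stone–Weierstrass theorem [Ka], they generate a dense $\mathbb K$-subalgebra of the continuous functions on $H\backslash U$.

Let $W=HW$ be open and closed. Approximating $1_W$ and clearing denominators gives $\Phi\in\mathcal F$ and $Q\in C$ such that $\mu(Q)<\infty$ and
$$\mu(\Phi(u)-1_W(u)Q)\ge\mu(Q)+1\quad\text{for all }u.$$
By (3), $\lambda(W)=0$ for every $\lambda\in\mathfrak a$. Thus $\Lambda\to k[[H\backslash U]]$ factors through $\Lambda/\mathfrak a$. It follows that $|H\backslash U/U^{p^r}|=O(p^{rs})$, and therefore
$$\dim H\ge\dim\mathfrak g-s\ge\dim\mathfrak k.\tag{4}$$

**Step 5: $H$ is trivial.** The algebra $\mathfrak h=\operatorname{Lie}H$ is the centralizer of the Killing orthogonal $\mathfrak k^\perp$, so it is algebraic. Over $\overline{\mathbb Q}_p$ write $\mathfrak h=\mathfrak s\oplus\mathfrak t\oplus\mathfrak n$. Here $\mathfrak s$ is semisimple, $\mathfrak t$ is toral and commutes with $\mathfrak s$, and $\mathfrak n$ is an ideal of nilpotent elements, orthogonal to $\mathfrak h$.

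Put $\mathfrak g'=[\mathfrak t,\mathfrak g]$. Write $\mathfrak n=\mathfrak n^0\oplus\mathfrak n'$, where $\mathfrak n^0$ centralizes $\mathfrak t$ and $\mathfrak n'\subset\mathfrak g'$. By Jacobson–Morozov,
$$\mathfrak k\supset[\mathfrak h,\mathfrak g]\supset\mathfrak s\oplus\mathfrak n^0\oplus\mathfrak g'.$$
Since $\mathfrak n'$ is isotropic in $\mathfrak g'$, we have $\dim\mathfrak n'\le\frac12\dim\mathfrak g'$. Since the weights of $\mathfrak t$ span $\mathfrak t^*$ and occur in opposite pairs, we have $\dim\mathfrak t\le\frac12\dim\mathfrak g'$.

By (4), these inclusions and inequalities are all equalities. Then $\mathfrak t\subset\mathfrak k^\perp$, so $\mathfrak t$ centralizes $\mathfrak h$. This gives $\mathfrak n'=0$, and hence $\mathfrak g'=\mathfrak t=0$. Now $\mathfrak h=\mathfrak k$ is a proper ideal of $\mathfrak g$, so it is zero. As $U$ is torsion-free, $H=1$. By Step 4, $\mathfrak a=0$. ∎

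### The counting formula

For a compact open $H\subset G$ and an admissible smooth $H$-representation $X$, put
$$\operatorname{rk}_HX=\frac{\operatorname{rank}_{k[[U]]}X^\vee}{[H:U]}.$$
This is independent of the open uniform subgroup $U\subset H$. The next argument is modelled on the uniqueness of rank functions on simple noetherian rings [JL].

**Corollary 3.1.** *Let $V_n$ be finite-dimensional $H$-subrepresentations of a fixed admissible representation, with $\dim V_n\to\infty$. For every admissible $X$,*
$$\dim\operatorname{Hom}_H(V_n,X)=(\operatorname{rk}_HX+o(1))\dim V_n.$$

*Proof.* Take $U\lhd H$ and $\Lambda=k[[U]]$. Fix any nonprincipal ultrafilter. For a finitely generated left module $M$, let $\chi(M)$ be the ultralimit of $\dim\operatorname{Hom}_\Lambda(M,V_n)/\dim V_n$. This function is additive on direct sums, subadditive in extensions, and does not increase on passing to quotients. Also $\chi(\Lambda)=1$ and $\chi(k)=0$.

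Suppose $\chi(\Lambda/\Lambda\lambda)>0$ for some $\lambda\ne0$. By noetherianity, this module has a quotient $M$ with $\chi(M)>0$ such that $\chi$ vanishes on all proper quotients of $M$. Then $M$ is infinite-dimensional, hence faithful by Theorem C.

Choose $m_1,m_2,\ldots\in M$ inductively so that $\mathfrak l_im_i\neq0$, where $\mathfrak l_i=\bigcap_{j<i}\operatorname{Ann}(m_j)$. This is possible because $M$ is torsion and $\Lambda$ is an Ore domain, so $\mathfrak l_i\ne0$. The module $M^s/\Lambda(m_1,\ldots,m_s)$ is filtered by quotients of the modules $M/\mathfrak l_im_i$, so $\chi$ vanishes on it. Thus $s\chi(M)\le1$ for every $s$, a contradiction.

We conclude that $\dim V_n/\lambda V_n=\dim\ker(\lambda|V_n)=o(\dim V_n)$ for all $\lambda\neq0$. Since $\operatorname{Hom}_H(V_n,X)$ is dual to $X^\vee\otimes_{k[[H]]}V_n$, the corollary follows when $X^\vee$ is torsion.

In general, $H$ has no nontrivial finite normal subgroup, so $k[[H]]$ is prime [AB2]. Inverting $\Lambda\setminus\{0\}$ therefore gives a simple artinian ring. Over that ring, $(X^\vee)^{[H:U]}$ and $k[[H]]^{\operatorname{rank}_\Lambda X^\vee}$ become isomorphic. Clearing denominators gives maps in both directions with torsion cokernels. The torsion case, applied to these cokernels, gives both required inequalities. ∎

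## 4. An inequality on the tree

This is the only section that uses $F\ne\mathbb Q_p$.

**Proposition 4.1.** *Assume $d\geq2$. Let $\pi$ be an irreducible admissible representation of $G$ with $\delta(\pi)=d$, such that $S$ is nilpotent on $\pi^{J_1}$. Put $V_n=\pi^{J_n}$ and $W_n=k[K]V_n$. Then*
$$\liminf_n\frac{\dim W_n}{\dim V_n}<\frac{q+1}2 .$$

*Proof.* Suppose not. We show that $\pi$ splits asymptotically along the two halves of the tree, and deduce that $S$ is not nilpotent. The last step is related to Schraen's work on finite presentation [Sc].

**Step 1: asymptotic splitting.** Put $a_n=\dim W_n$ and $b_n=\dim V_n$, so that $b_n\asymp q^n$. Since $W_n\subset\pi^{K_n}$, we have $W_n\cap wW_n=V_n$ and $W_n+wW_n\subset V_{n+1}$. Hence
$$b_{n+1}\ge2a_n-b_n\ge(q-o(1))b_n.\tag{5}$$

Let $n$ run through a sequence along which $b_n/q^n$ tends to its upper limit. By (5), every fixed forward shift of this sequence has the same property. So, for each fixed $i\ge0$, both inequalities in (5) at $n+i$ are equalities up to $o(q^n)$. After passing to a subsequence and shifting, we may assume $n=m+er$, where $m=2e+1$.

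Write $\approx$ for equality of subspaces up to dimension $o(q^n)$. Define increasing $I$-stable subspaces, depending on $n$, by
$$P_0=V_n,\qquad P_{i+1}=V_n+\sum_{g\in K/I,\ g\notin I}gwP_i .$$
By induction, $P_{i+1}\subset W_{n+i}\subset V_{n+i+1}$. We also have
$$k[K](P_i+wP_i)=P_{i+1}+wP_i,\qquad V_{n+i+1}\approx W_{n+i}+wW_{n+i}.$$
Another induction gives $P_i+wP_i\approx V_{n+i}$.

The estimate $\dim P_{i+1}\le a_n+q(\dim P_i-b_n)$ yields $\dim P_i\le\frac{q^i+1}2b_n+o(q^n)$. Since $b_{n+i}=q^ib_n+o(q^n)$, we obtain
$$P_i+wP_i\approx V_{n+i},\qquad P_i\cap wP_i\approx V_n.\tag{6}$$

**Step 2: the characteristic variety.** Let $U=J_m$ and $\Lambda=k[[U]]$. The group $U$ is uniform, and $U^{p^r}=J_{m+er}$. Give $J_i\setminus J_{i+1}$ the $p$-valuation $(i-2)/e$. Since $[J_i,J_j]\subset J_{i+j-1}$, Lazard's filtration [La] has commutative graded ring
$$\operatorname{gr}\Lambda=k[y_1,\ldots,y_d,h_1,\ldots,h_d,z_1,\ldots,z_d].$$
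The variables are the symbols of $g-1$, for basis elements $g$ of $N_{m-1}$, $T_m$ and $\bar N_m$ respectively. Say that a variable has *level* $i$ if $g\in J_{m+i}\setminus J_{m+i+1}$, where $0\le i<e$. After rescaling, it has weight $\rho_i=m-2+i$. Note that $\rho_{e-1}+1\le p\rho_0$.

Filter $M=\pi^\vee$ by the submodules $M\operatorname{Fil}^\bullet\Lambda$.

*Claim. Every monomial $\xi=h_\alpha$ or $\xi=y_\alpha z_\beta$ vanishes on every $d$-dimensional component of the support of $\operatorname{gr}M$.*

Let $\rho$ be the weight of $\xi$. Put $a=\rho_{e-1}+1$ and $D=a\rho+1$. Choose $s\geq1$ with $p^s\rho_0\ge D$, and put $j=es$.

For large $n=m+er$, the group $J_n/J_{n+j}$ is abelian. So the polynomial ring acts on $V_{n+j}$, with the variable attached to $g$ acting as $g^{p^r}-1$. We work in the abelian category of sequences of finite-dimensional modules over this ring, modulo the Serre subcategory of sequences of dimension $o(q^n)$. In this category the relations (6) are equalities.

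Put $P=P_j$ and $P'=wP_j$. The modular law and (6) give $P\cap V_{n+i}=P_i$ for $i\le j$, and similarly for $P'$.

Let $\mathfrak c_b$ be the ideal spanned by the monomials of weight at least $b$. For $0\leq i<e$, a vector killed by $\mathfrak c_{\rho_i+1}$ is killed by all variables of level greater than $i$ and by the $p$-th powers of all variables. It therefore lies in $V_{n+i+1}$. Thus
$$P[\mathfrak c_{\rho_i+1}]\subset P_{i+1}.$$
The right side is fixed by $K_{n+i}$, so it is killed by every variable $x$ of type $h$ or $z$ and level $i$. For such $x$ and every $b$, it follows that
$$x\,P[\mathfrak c_b]\subset P[\mathfrak c_{b-\rho_i-1}].$$
The same holds on $P'$ for variables of type $h$ or $y$. Every variable lowers the index $b$ by at least its weight. So $\xi$ lowers it by at least $\rho+1$ on both $P$ and $P'$.

The kernel of the surjection $P\oplus P'\to V_{n+j}$ is $V_n$, which is killed by all variables. Hence the preimage of $V_{n+j}[\mathfrak c_D]$ is killed by $\mathfrak c_{D+\rho_{e-1}}=\mathfrak c_{a(\rho+1)}$, and therefore by $\xi^a$. In terms of actual vector spaces, $\xi^a$ has rank $o(q^n)$ on $V_{n+j}[\mathfrak c_D]$.

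By the choice of $j$, this space contains $\pi[\operatorname{Fil}^{Dp^r}\Lambda]$, whose dual is $M/\operatorname{Fil}^{Dp^r}M$. There our operator is given by an element of $\Lambda$ with symbol $\xi^{ap^r}$, of weight $(D-1)p^r$. Its rank is therefore at least the dimension of the part of
$$\operatorname{gr}M/(\xi\text{-power torsion})$$
in degrees less than $p^r$. If the claim failed, this would be at least a positive constant times $p^{rd}\asymp q^n$. This proves the claim.

The only possible $d$-dimensional components are thus $\{h=z=0\}$ and $\{h=y=0\}$. Both occur, because $w$ interchanges them.

**Step 3: a quotient of $M$ that is finite over a unipotent group.** The largest submodule of $M$ of dimension less than $d$ is unchanged on shrinking $U$. It is therefore $G$-stable, hence zero. So $M$ is pure.

We use Björk's theorem [Bj, Appendix IV, 4.11]: over a Zariskian filtered ring with Auslander regular graded ring, a pure finitely generated module has a good filtration with pure graded module. Give $M$ such a filtration. The support does not change, so the associated primes of $\operatorname{gr}M$ are exactly $(h,z)$ and $(h,y)$.

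The $y_1$-power torsion and the $y_2$-power torsion of $\operatorname{gr}M$ then coincide. The quotient $\mathcal A$ by this submodule is nonzero, finitely generated and torsion-free over $k[y]$.

Put $R=k[[N_{m-1}]]$, and let $Y_i=g_i-1\in R$ have symbol $y_i$. For $v\in M$ and $i=1,2$, form the nondecreasing limit
$$\deg_i(v)=\lim_{b\to\infty}\big(\deg(vY_i^b)-b\deg Y_i\big).$$
If it is finite, put $\sigma_i(v)=y_i^{-b}\sigma(vY_i^b)$ for large $b$, where $\sigma$ denotes the symbol. This is a nonzero element of $\mathcal A[1/y_i]$.

Suppose $\deg_1(v)<\infty$. For large $b$ and all $c$, the symbol of $vY_1^bY_2^c$ maps to $y_1^by_2^c\sigma_1(v)\ne0$. Since $Y_1$ and $Y_2$ commute, this forces $\deg_2(v)<\infty$ and $\sigma_2(v)=\sigma_1(v)$.

The subspace $M^-=\{v:\deg_1(v)=\infty\}$ is a proper $\Lambda$-submodule. Indeed, $[U,U^{p^r}]\subset U^{p^{r+1}}$ gives $[\Lambda,Y_1^{p^r}]\subset\operatorname{Fil}^{p^{r+1}\rho_0}\Lambda$, and $p\rho_0>\deg Y_1$.

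The function $\deg_1$ defines a separated $R$-module filtration on $M/M^-$, bounded below. Its graded module embeds in $\mathcal A[1/y_1]\cap\mathcal A[1/y_2]$. This intersection is finitely generated and torsion-free over $k[y]$, as one sees by embedding $\mathcal A$ in a finite free module. Since $R$ is complete, $M/M^-$ is finitely generated and torsion-free over $R$.

**Step 4: the contradiction.** Put $\Gamma=N_0T_0\bar N_m=N_0T_0U$ and $R_0=k[[N_0]]$. Call a $\Gamma$-stable subspace $X\subset\pi$ *good* if $X^\vee$ is finitely generated and torsion-free over $R_0$, or equivalently over $R$. Finite sums of good subspaces are good. Summing the finitely many $N_0T_0$-translates of $(M/M^-)^\vee$ gives a nonzero good subspace.

Chains of good subspaces have bounded length. To see this, let $X\subsetneq X'$ be good and put $Z=(X'/X)^\vee$. This is a nonzero finitely generated torsion-free $R$-module. Choose $s$ such that $Z(g-1)\subset Z\mathfrak m_R^2$ for all $g\in U^{p^s}$. The group $U'=N_{m-1}U^{p^s}$ is uniform; let $\mathfrak m'$ be its augmentation ideal. The classes of these $g-1$ in $\mathfrak m'/\mathfrak m'^2$ kill $\operatorname{gr}^0_{\mathfrak m'}Z$, and hence all of $\operatorname{gr}_{\mathfrak m'}Z$ by commutativity. It follows that $Z\mathfrak m'^b=Z\mathfrak m_R^b$ for all $b$, so $\delta(X'/X)=d$. The multiplicity of $\pi$ now bounds the length of a chain.

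For good $X$, consider the natural $\Gamma$-map
$$\tilde X=\operatorname{Ind}_{N_1T_0\bar N_m}^{\Gamma}tX=\bigoplus_{u\in N_0/N_1}utX\longrightarrow\pi .$$
We have $\tilde X^\vee=\varphi^*X^\vee$, where $\varphi:R_0\to R_0$ is induced by conjugation by $t$ and is finite free of degree $q$. So the image of this map is good. Start with the largest good subspace and take images repeatedly. The resulting decreasing chain of nonzero subspaces stabilizes. We obtain a nonzero good $X$ for which the image is $X$.

Put $Z=X^\vee$. There is an exact sequence
$$0\to Z\to\varphi^*Z\to Q\to0.$$
The first two terms have equal rank, so a nonzero element of $R$ kills the $\Lambda$-module $Q$. By Theorem C, $Q$ is finite-dimensional.

Since $d\ge2$ and $Z$ is torsion-free, the local cohomology $H^1_{\mathfrak m_{R_0}}(Z)$ has finite length $\ell$. The long exact sequence and flat base change give $\ell=\dim Q+q\ell$. Hence $Q=0$.

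Thus $X=\bigoplus_uutX$, and $S:X\to X$ is injective. Choose $0\ne v\in X$ fixed by the pro-$p$ group $N_0T_1\bar N_m$. For $i\ge2$, the operator $S$ sends $N_0T_1\bar N_i$-invariants to $N_0T_1\bar N_{i-1}$-invariants. So $S^{m-1}v\in\pi^{J_1}$, and no power of $S$ kills it. This contradicts the hypothesis. ∎

## 5. The Hecke action detects small subrepresentations

Fix $\Theta$, $\Omega$ and $\mathbb T$ as in Proposition 2.1. We may assume that $\mathbb T$ acts faithfully. Choose a power series ring $A\subset\mathbb T$ over $k$ such that $\mathbb T$ is finite over $A$.

**Lemma 5.1.** *We have $\dim A=2d$. A $G$-subrepresentation $\Sigma\subset\Omega$ has $\delta(\Sigma)<3d$ if and only if a nonzero element of $A$ kills it.*

*Proof.* Consider the category of smooth representations that are locally of finite length and whose constituents occur in $\Omega[\mathfrak m_{\mathbb T}]$. It contains $\Omega$. Let $\mathcal J$ be an injective envelope of the sum of its finitely many simple objects, and put $\mathcal R=\operatorname{End}(\mathcal J)$. By [Ga, Ch. IV], the functor $\mathbf M=\operatorname{Hom}_G(-,\mathcal J)$ is an anti-equivalence onto pseudocompact left $\mathcal R$-modules.

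The module $M=\mathbf M(\Omega)$ is noetherian over $\mathcal R$, because $\Omega$ is artinian and finitely generated submodules are closed. It is finitely generated over $A$ by (c) and Nakayama's lemma.

*Subquotients stable under $A$.* For such a subquotient $X$, let $s$ be the Krull dimension of $\mathbf M(X)$ over $A$. If $s=0$, then $X$ has finite length and $\delta(X)\in\{0,d\}$. We claim that
$$\delta(X)=d+s\qquad\text{if }s\ge1.\tag{7}$$

Filtering by the submodules killed by maximal associated primes, we may assume that $\mathbf M(X)$ is torsion-free over $A/\mathfrak q$ for some prime $\mathfrak q$. Choose $x\in\mathfrak m_A\setminus\mathfrak q$. It is surjective and locally nilpotent on $X$.

Additivity of multiplicities gives $\delta(X[x])<\delta(X)$. Conversely, put $Y=X^\vee$ and let $\mathfrak m$ be the maximal ideal of $k[[U]]$. Choose $c$ with $x^cY\subset Y\mathfrak m$. Then
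$$\dim Y/Y\mathfrak m^n\le cn\,\dim Y/(xY+Y\mathfrak m^n).$$
Thus $\delta(X)=\delta(X[x])+1$.

The space $X[x]$ is infinite-dimensional. Otherwise $X$ would be a union of finite-dimensional representations. It would then be fixed by $\mathrm{SL}_2(F)$, hence finite-dimensional by admissibility. Since $\mathbf M(X[x])$ has dimension $s-1$, induction proves (7). Taking $X=\Omega$ gives $\dim A=2d$, and the lemma follows for $A$-stable $\Sigma$.

*Arbitrary subrepresentations.* The image $\bar{\mathcal R}$ of $\mathcal R$ in $\operatorname{End}_A(M)$ satisfies a polynomial identity. It embeds in a finite power of $M$, so it is left noetherian. Such a ring is left fully bounded [MR, §13.6]. By Cauchon's theorem [GW, Ch. 9], for every finitely generated module $Z$ over it, $\bar{\mathcal R}/\operatorname{Ann}Z$ embeds in a finite power of $Z$.

Apply this to $Z=\mathbf M(\Sigma)$. Then $M/(\operatorname{Ann}Z)M$ is a subquotient of a finite power of $Z$. It corresponds to an $A$-stable subrepresentation $\Sigma'\supset\Sigma$ with $\delta(\Sigma')=\delta(\Sigma)$. This proves the "only if" direction. For the converse, apply the $A$-stable case to $\Omega[\alpha]$, where $0\neq\alpha\in A$. ∎

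**Lemma 5.2.** *A faithful profinite $A$-module has a non-torsion element.*

*Proof.* Let $\mathcal H\neq0$ be a profinite torsion module. We show that it has nonzero annihilator, by induction on $s=\max_h\dim Ah<\dim A$.

For each integer $c$, the set of $h$ satisfying
$$\dim_kA/(\operatorname{Ann}h+\mathfrak m_A^n)\le cn^s\quad\text{for all }n\ge1$$
is closed, by compactness of $A$. These sets cover $\mathcal H$. By Baire's theorem, one of them contains a coset of an open subgroup. The $s$-dimensional multiplicity of $Ah$ is subadditive in $h$, so it is bounded on all of $\mathcal H$, say by $b$.

There are at most $b$ associated primes of $\mathcal H$ of dimension $s$. Indeed, a sum of elements having distinct such primes as annihilators has all these primes in its support. The localization of any $Ah$ at one of these primes has length at most $b$.

Choose $\alpha\ne0$ in the product of their $b$-th powers. Then either $\alpha\mathcal H=0$, or all cyclic submodules of $\alpha\mathcal H$ have dimension less than $s$. Induction finishes the proof. ∎

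## 6. Proofs of Theorems A and B

Assume that $p$ is odd and $d\ge2$. Let $\pi\subset\Omega$ be irreducible. As in [Fu], we use the chain complex of the building. For the barycentrically subdivided tree, tensoring it with $\pi$ gives
$$0\to\operatorname{c-Ind}_I^G\pi\to\operatorname{c-Ind}_K^G\pi\oplus\operatorname{c-Ind}_{\tilde I}^G\pi\to\pi\to0.$$
Since $\Omega$ is injective over $K$ and over $\tilde I$, Frobenius reciprocity gives
$$\mathcal H(\pi):=\operatorname{Ext}^1_G(\pi,\Omega)=\frac{\operatorname{Hom}_I(\pi,\Omega)}{\operatorname{Hom}_K(\pi,\Omega)+\operatorname{Hom}_{\tilde I}(\pi,\Omega)}.\tag{8}$$
This is a profinite $A$-module.

**Proposition 6.1.** *The $A$-module $\mathcal H(\pi)$ has a non-torsion element.*

*Proof.* By (b) and (c), Proposition 4.1 applies to $\pi$. By injectivity of $\Omega|_I$, the module (8) surjects onto
$$\mathcal H_n=\operatorname{coker}\big(\operatorname{Hom}_K(W_n,\Omega)\oplus\operatorname{Hom}_{\tilde I}(V_n,\Omega)\to\operatorname{Hom}_I(V_n,\Omega)\big).$$
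Corollary 3.1 gives
$$\dim\mathcal H_n\ge\operatorname{rk}_I\Omega\cdot\Big(\frac{\dim V_n}2-\frac{\dim W_n}{q+1}\Big)-o(\dim V_n).$$
By Proposition 4.1, there is $\varepsilon>0$ such that $\dim\mathcal H_n\geq\varepsilon\dim V_n$ for infinitely many $n$.

Let $0\ne\alpha\in A$. Its kernel and cokernel on $\operatorname{Hom}_I(V_n,\Omega)$ have the same dimension. By Lemma 5.1 and Corollary 3.1,
$$\dim\mathcal H_n/\alpha\mathcal H_n\le\dim\operatorname{Hom}_I(V_n,\Omega[\alpha])=o(\dim V_n).$$
So $\alpha\mathcal H(\pi)\ne0$, and Lemma 5.2 applies. ∎

**Proof of Theorem B.** Choose an extension $0\to\Omega\to\mathcal E\to\pi\to0$ whose class is non-torsion. Let $\tau\subset\mathcal E$ be generated by a vector outside $\Omega$. It is admissible and surjects onto $\pi$.

The class of $\mathcal E$ comes from $\operatorname{Ext}^1_G(\pi,\tau\cap\Omega)$, so no nonzero element of $A$ kills $\tau\cap\Omega$. By Lemma 5.1, $\delta(\tau)=3d$. All constituents of $\tau$ have $\delta\le d$, so $\tau$ has infinite length. ∎

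**Proof of Theorem A.**

*Changing the gluing.* By (a), every $\theta\in\operatorname{End}_I(\Omega)$ has a lift $\tilde\theta\in\operatorname{End}_I(\Theta)$. Fix one, and put $\phi_\theta=1+\varpi\tilde\theta$. Let $K$ act on $\Theta$ as before, and let $g\in\tilde I$ act by $\phi_\theta g\phi_\theta^{-1}$. These actions agree on $I$, so they define an action of $G=K*_I\tilde I$. We obtain an admissible unitary Banach representation $\Pi_\theta$ on $\Theta[1/p]$, whose reduction is still $\Omega$.

Call $\theta$ *bad for $\pi$* if $\Pi_\theta$ has a closed subrepresentation whose reduction $\Sigma\subset\Omega$ contains $\pi$ and satisfies $\delta(\Sigma)<3d$.

*Claim. If $\theta$ and $\theta'$ are bad for $\pi$, then the class of $(\theta-\theta')|_\pi$ in (8) is torsion.*

By Lemma 5.1, choose $0\ne\alpha\in A$ killing both reductions. Let $\mathcal E$ be the preimage of $\pi$ in $\Theta/\varpi^2$, and identify $\varpi\Theta/\varpi^2\Theta$ with $\Omega$.

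Intersect $\mathcal E$ with the image of the unit ball of the closed subrepresentation for $\theta$. The resulting submodule surjects onto $\pi$ and meets $\Omega$ in $\Sigma$. So $\alpha:\Omega\to\Omega$ extends to a map $f:\mathcal E\to\Omega$ that vanishes on this submodule and is $G$-equivariant for the $\theta$-action. Define $f'$ in the same way for $\theta'$.

Then $f-f'$ factors through a $K$-map $\pi\to\Omega$. The maps $f\phi_\theta$ and $f'\phi_{\theta'}$ are $\tilde I$-equivariant for the original action. Their difference is the map
$$(f-f')+\alpha(\theta-\theta')|_\pi:\pi\to\Omega.$$
Thus $\alpha(\theta-\theta')|_\pi$ vanishes in (8), which proves the claim.

*Choosing $\theta$.* The map $\operatorname{End}_I(\Omega)\to\mathcal H(\pi)/\text{torsion}$ is surjective, and its target is infinite by Proposition 6.1. So the elements that are bad for $\pi$ lie in one coset of a subgroup of infinite index.

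There are only finitely many irreducible $\pi\subset\Omega$, since each is generated by an element of the finite set $\Omega^{J_1}$. By B. H. Neumann's lemma, finitely many cosets of subgroups of infinite index cannot cover a group. Choose $\theta$ that is bad for no $\pi$. Every nonzero subrepresentation of $\Omega$ contains an irreducible one, so
$$\text{every nonzero closed subrepresentation of }\Pi_\theta\text{ has }\delta=3d.\tag{9}$$

*Absolute irreducibility.* Property (9) persists over any finite extension $L'/L$. Indeed, a nonzero closed subrepresentation of $\Pi_\theta\otimes L'$, viewed over $L$, has a nonzero projection to $\Pi_\theta$. The image of this projection is closed by admissibility.

Among all $L'$ and all irreducible closed $\Pi\subset\Pi_\theta\otimes L'$, choose a pair for which the dual of $\Pi$ has minimal rank over $\mathcal O_{L'}[[U]][1/p]$. This rank is positive by (9).

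Let $L''/L'$ be finite Galois, and let $\Pi''\subset\Pi\otimes L''$ be closed and irreducible. By minimality, $\Pi''$ has the same rank as $\Pi$. Two distinct Galois conjugates of $\Pi''$ would give a subrepresentation of twice that rank, which is impossible. So $\Pi''$ descends to $L'$ and equals $\Pi\otimes L''$. Thus $\Pi$ is absolutely irreducible, and $\delta(\Pi)=3d$.

*The remaining assertions.* An infinitesimal character would force $\delta(\Pi)<2d$ by [DPS2, §1], so there is none. The constituents of the reduction of $\Pi$ have $\delta\le d$, so the reduction has infinite length.

Finally, endomorphisms of irreducible admissible locally analytic representations are algebraic over the coefficient field [DS]. If $\Pi^{\rm la}$ had finite length, then after a finite extension it would have a finite filtration whose graded pieces have infinitesimal characters. Such pieces have dimension at most $2d$ [DPS2, §1]. But $\Pi^{\rm la}$ has the same dimension as $\Pi$, by faithful flatness of the distribution algebra [ST]. So $\Pi^{\rm la}$ has infinite length. ∎
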